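\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\ud}{\mathrm d}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bB}{\mathbb B}
\newcommand{\bK}{\mathbb K}
\newcommand{\bM}{\mathbb M}
\newcommand{\sD}{\mathsf D}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\tr}{\tilde r}
\newcommand{\tom}{\tilde\omega}

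\begin{document}
\title[Liquid and gaseous bodies in general relativity]{Well-posedness for liquid and gaseous bodies with free boundary in general relativity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Einstein's equations coupled to a perfect fluid which fills a bounded region and is surrounded by vacuum. For data satisfying the compatibility conditions of all orders we prove local existence, geometric uniqueness, and smooth dependence on parameters. No symmetry is assumed. The fluid may have vorticity and variable entropy, and its density may behave like any power $\alpha\geq0$ of the distance to the free boundary. The case $\alpha=0$ is that of a liquid, and includes the hard phase model. The case $\alpha>0$ is that of a gaseous star with a physical vacuum boundary. The proof rests on writing the linearized equations, in both cases, as one symmetric system whose spatial part does not depend on the background.
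\end{abstract}
\maketitle

\section{Introduction}
A self-gravitating perfect fluid is described by a Lorentzian metric $g$, a unit timelike velocity $u$, a number density $n$, an entropy per particle $s$, an energy density $\rho$ and a pressure $p$. They satisfy
\begin{equation}\label{eq:EE}
\mathrm{Ric}-\tfrac12(\mathrm{tr}_g\mathrm{Ric})\,g=\mathsf T,\qquad \nabla_\mu(nu^\mu)=0,\qquad u^\mu\nabla_\mu s=0,
\end{equation}
where $\mathsf T=(\rho+p)u\otimes u+pg$ in the fluid and $\mathsf T=0$ in the surrounding vacuum. On the free boundary $p$ vanishes and $u$ is tangential.

We assume that $n,\rho,p$ are functions of $s\in\R$ and of a variable $r\in[0,r_*)$, and that for some real number $\alpha\geq0$
\begin{equation}\label{eq:eos1}
\tilde n:=\frac n{r^\alpha},\quad \frac\rho n,\quad \frac p{rn}\qquad\text{are smooth and positive on }[0,r_*)\times\R.
\end{equation}
With $\sigma=(\rho+p)/n$ the enthalpy, we also require
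\begin{equation}\label{eq:eos2}
\p_r\rho=\sigma\,\p_rn,\qquad 0<\p_rp\leq\p_r\rho\qquad\text{for }r>0.
\end{equation}
These are the first law of thermodynamics and the bound $0<c_s\leq1$ on the sound speed.

When $\alpha=0$ we may take $r=p$. This covers every smooth causal equation of state with positive density at zero pressure, that is, every \emph{liquid}. The hard phase model is $\rho=1+p$, $n=\sqrt{1+2p}$. When $\alpha>0$ the fluid is a \emph{gas} with adiabatic exponent $\gamma=1+1/\alpha$ at low density. Examples, in the range where $c_s\le1$, are the polytropes $p=\rho^\gamma$, with $r=\rho^{\gamma-1}$ and $n=r^\alpha(1+r)^{-\alpha}$, and the ideal gases $n=r^\alpha e^{-s}$, $p=nr$, $\rho=n(1+\alpha r)$.

The density is singular at the boundary, and this limits the number of derivatives the metric can have across it. We therefore measure regularity by tangential derivatives. Let $\Omega\subset\R^3$ be a bounded open set with smooth boundary, of any topology and not necessarily connected. Fix a smooth function $d$ which is positive in $\Omega$, negative outside $\overline\Omega$, constant near infinity, and equal to the signed distance near $\p\Omega$. On $[0,T]\times\R^3$, with coordinates $(y^\kappa)=(t,y)$, let
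\[
\cZ=\{\p_t,\ d\,\p_i,\ (\p_id)\p_j-(\p_jd)\p_i\}.
\]
For $\mathcal O=\Omega$ or $\R^3$, let $X^0(\mathcal O)$ consist of the functions $f$, smooth on $[0,T]\times(\mathcal O\setminus\p\Omega)$, such that $Z^\beta f$ is bounded for every product $Z^\beta$ of fields in $\cZ$. For an integer $j\geq1$, let $X^j(\mathcal O)$ consist of the functions whose distributional derivatives in $\mathcal O$ of order at most $j$ lie in $X^0(\mathcal O)$. For instance $\max(d,0)^{2+\alpha}\in X^2(\R^3)$. So is every $C^1$ function which is smooth, with bounded derivatives, on either side of $\p\Omega$. A function is \emph{flat} if it vanishes to infinite order at $t=0$, and a subscript $0$ denotes the subspace of flat functions.

We regard $(t,y)$ as Lagrangian labels. A \emph{configuration} is a quadruple $\Phi=(\eta,r,s,g)$ with
\begin{equation}\label{eq:reg}
\eta-\id\in X^2(\R^3),\qquad g\in X^2(\R^3),\qquad \tr:=r/d\in X^1(\Omega),\qquad s\in X^2(\Omega),\quad \p_ts=0.
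\end{equation}
Here $\eta=(\eta^0,\dots,\eta^3)$ are local coordinates on the spacetime $[0,T]\times\R^3$, and $g=(g_{\mu\nu})$ are the components in these coordinates of a Lorentzian metric with bounded inverse. We write
\[
D_\mu=\frac{\p}{\p\eta^\mu},\qquad J=\det\p\eta,\qquad v=\p_t\eta,\qquad N=\sqrt{-g(v,v)},\qquad u=v/N,
\]
and require that
\begin{equation}\label{eq:pos}
J,\quad v^0,\quad -g(v,v),\quad -g^{00},\quad -g^{-1}(\ud t,\ud t),\quad r_*-r,\quad \tr\qquad\text{have positive lower bounds.}
\end{equation}
The fluid occupies $[0,T]\times\Omega$, so the boundary conditions and the entropy equation are built into the definition. In the coordinates $\eta$ the metric is $C^{1,1}$ and the free boundary is a smooth hypersurface. The lower bound on $\tr$ is the Taylor sign condition when $\alpha=0$. When $\alpha>0$ it is the physical vacuum condition $c_s^2\sim d$.

A configuration is a \emph{solution} if \eqref{eq:EE} holds off $\p\Omega$. Since the metric is $C^{1,1}$, Einstein's equations then hold in distributions. It is a \emph{formal solution} if \eqref{eq:EE} holds off $\p\Omega$ to infinite order at $t=0$. Its \emph{initial data} are the first and second fundamental forms of $\{t=0\}$, together with $r$, $s$ and the tangential part of $u$ on that slice. Data are \emph{compatible} if they are the data of a formal solution. Finally, $\eta$ are wave coordinates if $H^\lambda:=g^{\mu\nu}\Gamma^\lambda_{\mu\nu}$ vanishes.

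\begin{theorem}\label{thm:main}
Assume \eqref{eq:eos1} and \eqref{eq:eos2} with any $\alpha\geq0$.
\begin{enumerate}
\item[(i)] All compatible data are the data of a solution, on some interval $[0,T]$ with $T>0$.
\item[(ii)] Two solutions with the same data are isometric near $\{t=0\}$, by a map which fixes the initial slice and preserves $u$, $r$ and $s$.
\item[(iii)] Let $\Phi_\varepsilon$ be a smooth curve of formal solutions on an arbitrary interval $[0,T]$, each with $H$ flat. Suppose $\Phi_0$ is a solution with $H=0$. Then for small $|\varepsilon|$ the data of $\Phi_\varepsilon$ have a solution on all of $[0,T]$, which depends smoothly on $\varepsilon$ and equals $\Phi_0$ at $\varepsilon=0$.
\item[(iv)] If $\alpha$ is an integer and the formal solution in \emph{(i)} is smooth up to $\p\Omega$ from both sides, then the solution can be taken to have the same property.
\end{enumerate}
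\end{theorem}

Every solution is a formal solution, so compatibility is necessary as well as sufficient in (i). In Section~\ref{subsec:data} we use (iii) to evolve perturbations of static stars, without symmetry, for arbitrarily long times.

Miao and Shahshahani \cite{MS}, building on \cite{MSW}, proved well-posedness of the coupled free boundary problem for the irrotational hard phase model on a domain diffeomorphic to a ball. Hao, Huo and Miao \cite{HHM} extended this to barotropic liquids with vorticity. Both works require the density to be positive at the boundary and the pressure to depend on the density alone. Elastic bodies were treated in \cite{AOS}, and liquids on a fixed spacetime in \cite{Tr,Ol,MSW,GL}. Trakhinin \cite{Tr} allows variable entropy. He also outlines an extension to self-gravitating liquids, but states no theorem for them.

For gases, the Newtonian physical vacuum problem was solved in \cite{CS,JM}. On Minkowski space, a priori estimates are due to \cite{JLM,HSS}, well-posedness for polytropes to \cite{DIT}, and linearized estimates for the ideal gas to \cite{Lu}. With Einstein's equations included, the theorems of Rendall \cite{Re} and Brauer and Karp \cite{BK} concern bodies whose boundary falls freely, which excludes the physical vacuum condition and static stars. Makino \cite{Ma} constructed spherically symmetric solutions with a physical vacuum boundary near equilibrium.

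To our knowledge, Theorem~\ref{thm:main} is the first existence theorem for the Einstein--Euler equations with a physical vacuum boundary and no symmetry. For liquids it removes the barotropic and topological assumptions of \cite{MS,HHM}, and its uniqueness statement does not refer to a gauge. In one respect it gives less than those papers. It assumes infinitely many tangential derivatives, and does not recover their propagation of a Sobolev norm of finite order.

Several of our tools are borrowed. We use Hamilton's Nash--Moser theorem \cite{Ha}; Nash--Moser methods were applied to free boundary fluids in \cite{Li,Tr,Ma}. The plan of working in wave coordinates and solving for the metric separately from the fluid appears in the outline in \cite{Tr}. Our linear unknowns are versions of Alinhac's good unknown \cite{Al}, or of the Eulerian perturbations of \cite{FS}. Tangential regularity is a classical tool for discontinuous waves \cite{Me}, and the operator form \eqref{eq:abs} below is in the spirit of \cite{Pi}.

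\subsection{Equations in wave coordinates and the outline of the proof}\label{subsec:eqs}
Greek indices run from $0$ to $3$. The indices $a,b$ refer to $\eta^1,\eta^2,\eta^3$, and $i,j$ to $y^1,y^2,y^3$. Set
\[
\fp=\frac{\p_rp}n,\qquad \vartheta=\frac{\p_sp}{r\,\p_rp},\qquad \Lambda=\p_r\log n=\frac\alpha r+\p_r\log\tilde n .
\]
By \eqref{eq:eos1} and \eqref{eq:eos2}, $\fp$ and $\vartheta$ are smooth up to $r=0$, and $0<\fp\leq\sigma\Lambda$. Let $m=d^\alpha$ in $\Omega$ and $m=0$ outside. The \emph{reduced system} is $\cC=\cM=\cE=0$, where
\begin{align}
\cC&=\alpha\log\tr+\log\tilde n+\log\big(J\sqrt{|g|}/N\big)-\log\fn_0&&\text{in }\Omega,\label{eq:C}\\
\cM_a&=\frac\sigma\fp\Big(\frac{\p_tu_a}N-\frac12u^\kappa u^\lambda D_ag_{\kappa\lambda}\Big)+\frac{u_a}N\p_tr+\omega_a,\qquad \omega_a=D_ar+r\vartheta D_as&&\text{in }\Omega,\label{eq:M}\\
\cE&=D_\kappa(g^{\kappa\lambda}D_\lambda g)-Q(g,Dg)+J^{-1}m\Theta&&\text{in }\R^3.\label{eq:E}
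\end{align}
Here $\fn_0\in X^1(\Omega)$ is independent of $t$ and is chosen so that $\cC=0$ initially. The smooth function $Q$ and the tensor $\Theta$ are defined by
\[
2\mathrm{Ric}_{\mu\nu}-2\nabla_{(\mu}H_{\nu)}=-D_\kappa(g^{\kappa\lambda}D_\lambda g_{\mu\nu})+Q_{\mu\nu},\qquad
\Theta=\frac{2\fn_0N}{\sqrt{|g|}}\Big(\sigma\,u\otimes u+\big(\frac\sigma2-\frac pn\big)g\Big).
\]
Since $J\sqrt{|g|}\,\nabla_\mu(nu^\mu)=\p_t(nJ\sqrt{|g|}/N)$, conservation of particles is equivalent to $\cC=0$. The quantities $n\fp\cM_a$ are the spatial components of the covector $(\rho+p)\nabla_uu+\nabla p+u\nabla_up$. This covector annihilates $v$, so $\cM=0$ is the momentum equation. When $\cC=H=0$, the equation $\cE=0$ is Einstein's equation.

The functions $\eta^0$, $s$ and $\fn_0$ are held fixed, and the unknowns are $\eta^a$, $\tr$ and $g$. Let
\[
\tilde\p_i=\p_i-\frac{\p_i\eta^0}{v^0}\p_t,\qquad e_i^a=\tilde\p_i\eta^a,\qquad\text{so that}\quad\tilde\p_i=e_i^aD_a,\quad \det e=J/v^0.
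\]
Fix a cutoff $\chi$ which has small support and equals $1$ near $0$. Outside $\Omega$ the choice of $\eta$ is a matter of labelling. We extend corrections to it by the operator $E:X^2(\Omega)\to X^2(\R^3)$ given along each normal line by $Ef(d)=\chi(d)\big(3f(-d)-2f(-2d)\big)$ for $d<0$.

For any configuration, $\cE\in X^0(\R^3)$ and $\cC,\cM\in X^1(\Omega)$. The tangential part of $\cM$ is more regular. With $W=(r,s,g)$ we have $\cM_a=\cA_a+C_ID_aW^I$, where $\cA$ is a smooth function of $(v,\p_tv,W,\p_tW)$ and $C_I$ is a smooth function of $(v,W)$. If $Z=Z^i\p_i$ is tangent to $\p\Omega$ and $\tilde Z=Z^i\tilde\p_i=Z-(Z\eta^0/v^0)\p_t$, then
\begin{equation}\label{eq:Mtan}
\cM_a\tilde Z\eta^a=\cA_a\tilde Z\eta^a+C_I\tilde ZW^I\in X^2(\Omega).
\end{equation}
Accordingly we let
\[
\cY=\{(f_i)\in X^1(\Omega):\ Z^if_i\in X^2(\Omega)\text{ for all spatial }Z\in\cZ\}.
\]
For $f\in X^1(\Omega)$, let $f^\flat$ be the boundary value of $f$, extended constantly along normals and multiplied by $\chi(d)$. Put $f^\sharp=f-f^\flat$. Then $f^\flat$ is smooth and $f^\sharp\in dX^0$. We replace $\cM$ by
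\begin{equation}\label{eq:P}
\cP_i=\cM_i^\flat+\cM_a^\sharp e^a_i ,
\end{equation}
which lies in $\cY$ by \eqref{eq:Mtan}. As $\cP=\cM$ on $\p\Omega$, we have $\cP=0$ if and only if $\cM=0$. The point of \eqref{eq:P} is that $\cP$ takes values in a fixed space, while the extra term in its linearization has a coefficient that vanishes on $\p\Omega$.

There are three main steps in the proof. First, moving the body produces a singular source in the linearized Einstein equations, which for a liquid is a surface measure. If $\cE=0$ on the background, this source is the divergence of $m\Theta$ times the displacement, and it can be absorbed into the flux variable of the wave equation. For this reason we solve for the metric before solving for the fluid.

Second, the whole linearized problem then takes the form $\bM\p_tU+\bK U+\bB U=F$. Here $\bK$ is a skew-adjoint operator which does not depend on the background and is invariant under the flows of $\cZ$. This gives tangential estimates of all orders.

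Third, the two normal derivatives in \eqref{eq:reg} are recovered from a Fuchsian equation in $d$ and an ordinary differential equation in $t$. Section~\ref{sec:est} carries out these steps. Section~\ref{sec:it} contains the nonlinear argument.

\subsection{The initial data}\label{subsec:data}
Away from $\p\Omega$, compatibility amounts to the constraint equations. At $\p\Omega$ it asks that the time derivatives computed from the equations keep the regularity \eqref{eq:reg}, and in particular that those of $r$ vanish there. Conditions of this kind, on the gravitational field as well as on the matter, are imposed to finite order in \cite{AOS,MS,HHM}. We do not parametrize all compatible data, but we now construct a large family.

By a \emph{static star} we mean a static, spherically symmetric solution with constant entropy, a regular centre, finite radius and Schwarzschild exterior. They exist, for example, in the hard phase model \cite{FSc} and for polytropes with $0<\alpha<3$ \cite{RR}.

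\begin{corollary}\label{cor:star}
Fix a static star and $T>0$. Consider a smooth family of solutions of the constraint equations which equals the data of the star at $\varepsilon=0$, and differs from them by smooth functions supported in a fixed compact set disjoint from the surface. For small $|\varepsilon|$ these data are compatible, and their solution exists on $[0,T]$.
\end{corollary}

To obtain such families, add $\varepsilon$ times arbitrary smooth perturbations, compactly supported in $\Omega$, to the two fundamental forms and to $s$. The constraints then prescribe the energy and momentum densities. These determine $r$ and $u$ by the implicit function theorem, because $\p_r\rho>0$ and $\rho+p>0$ in $\Omega$. Since $T$ is arbitrary, the solutions are followed past the time at which signals from the perturbation reach the surface.

\begin{proof}
Write the metric of the star as $-e^{2\phi}\ud t^2+\ud\ell^2+R^2g_{S^2}$. With primes denoting $\ud/\ud\ell$, the Tolman--Oppenheimer--Volkoff equations are
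\[
R'=\sqrt{1-2M/R},\qquad M'=\tfrac12\rho R^2R',\qquad \phi'=\frac{M+\frac12pR^3}{R^2R'},\qquad \fp\,r'=-\sigma\phi'.
\]
In particular $r'<0$ at the surface $\ell=\ell_0$. Put $d=\ell_0-\ell$. Suppose that $k$ applications of $d\p_d$ leave $M$, $R$ and $r/d$ bounded near the surface. By these equations and $p'=n\fp r'$, the same holds with $k+1$ for $M,R,r,p$. It then holds for $r'$, and for its average $-r/d$. Hence $M,p\in X^1$ and $R,\phi,r\in X^2$ near the surface.

For $\hat x\in S^2$, the functions $t$ and $L(\ell)\hat x^a$ solve the wave equation if $(e^\phi R^2L')'=2e^\phi L$. The solution with $L(0)=0$ and $L'(0)>0$ has $L'>0$ everywhere, and $L'\in X^2$ near the surface. After normalization it equals $R-M+O(R^{-2})$ at infinity. We use these wave coordinates as labels, which preserves $X^2$ by the argument of Lemma~\ref{lem:relabel}. The star is then a solution with $\eta=\id$ and $H=0$.

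For the perturbed data keep the initial lapse and shift, and choose $D_0g_{0\mu}$ so that $H=0$ initially. Take $\eta^0=t$, and $\eta=\id$ at $t=0$ and outside $\Omega$. The reduced system determines all time derivatives at $t=0$ (see \eqref{eq:coercive}), and they are the static ones outside the compact set. Sum them by Borel's lemma, smoothly in $\varepsilon$ and so that the sum is static at $\varepsilon=0$. The constraints imply in the usual way \cite{CB} that $H$ is flat. We thus have a curve of formal solutions, and Theorem~\ref{thm:main}(iii) applies.
\end{proof}

\section{Estimates for the Linearized Equations}\label{sec:est}
Let $|f|_k$ denote the norm of $f$ in its space which involves at most $k$ fields of $\cZ$. Let $|\Phi|_k$ be the sum of these norms for $\eta-\id$, $\tr$, $s$, $g$ and $\fn_0$. A quantity depending on $(\Phi,f)$ satisfies \emph{tame estimates} if, locally in $(\Phi,f)$, its $k$th norm is at most $C_k(1+|\Phi|_{k+k_0}+|f|_{k+k_0})$ for all $k$, with $k_0$ independent of $k$. Such estimates are preserved by composition.

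A dot denotes the derivative along a variation $(\xi,\varrho,\dot g)$ of $(\eta^a,\tr,g)$. Thus $\dot r=d\varrho$. A linear map is \emph{causal} if its output vanishes for $t\leq t_0$ whenever its input does. The goal of this section is the following proposition, which is proved in Section~\ref{subsec:proofprop}.

\begin{proposition}\label{prop:main}
Let $\Phi$ be a configuration.
\begin{enumerate}
\item[(a)] For each $F\in X_0^0(\R^3)$ there is a unique $\dot g\in X^2_0(\R^3)$ such that $\dot\cE=F$ along $(0,0,\dot g)$.
\item[(b)] Suppose $\cE=0$. For each $(f_0,f)\in X_0^1(\Omega)\times\cY_0$ there is a unique
$(\xi,\varrho,\dot g)\in X_0^2(\Omega)\times X_0^1(\Omega)\times X_0^2(\R^3)$
such that $\dot\cE=0$, $\dot\cC=f_0$ and $\dot\cP=f$ along $(E\xi,\varrho,\dot g)$.
\end{enumerate}
Both solution operators are causal and satisfy tame estimates.
\end{proposition}

\subsection{Tangential calculus}
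For real $j<0$ put $X^j=|d|^jX^0$. The index $j$ is always a negative real number or a nonnegative integer. Near $\p\Omega$ we use normal coordinates. There we may replace $\cZ$ by $\p_t$, $d\p_d$ and the coordinate fields $Z_1,Z_2$ of finitely many charts of $\p\Omega$. We write $O_j(\cdots)$ for a linear expression in the listed arguments whose coefficients lie in $X^j$ and satisfy tame estimates in $\Phi$, and we set $O=O_0$.

\begin{lemma}\label{lem:calc}
The following statements hold with tame estimates. Statements \emph{(b)--(e)} are understood on one side of $\p\Omega$, near $\p\Omega$.
\begin{enumerate}
\item[(a)] The fields of $\cZ$ act on each $X^j$. For $j\geq0$, $X^j$ is closed under products and smooth functions, and $X^0X^j\subset X^j$ for $j<0$. For $j\geq1$, multiplication by $d$ is an isomorphism of $X^{j-1}$ onto $\{f\in X^j: f|_{\p\Omega}=0\}$.
\item[(b)] If $j>-1-\alpha$, $(d\p_d+\alpha+1)f\in X^j$, and $|d|^{\alpha+1}f\to0$ at $\p\Omega$, then $f\in X^j$.
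\item[(c)] If $f,\p_df\in X^j$ and $j\neq-1$, then $f\in X^{j^+}$. Here $j^+=0$ for $-1<j<0$, and $j^+=j+1$ otherwise.
\item[(d)] If $b>-1$ and every $Z^\beta f$ is bounded in $L^2(|d|^b\ud y)$ uniformly in $t$, then $f\in X^{-(b+1)/2}$.
\item[(e)] If $\p_tf-O_{\max(j,0)}(f)\in X^j$ and $f(0)$ is smooth up to $\p\Omega$, then $f\in X^j$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the variable $\log|d|$, the space $X^0$ becomes the space of functions with bounded derivatives of all orders on a half cylinder. This gives the interpolation inequalities for the norms $|\cdot|_k$, and the product and composition estimates. For the last claim in (a), use $\p_d^j(df)=(d\p_d+j)\p_d^{j-1}f$, and $f(d)/d=\int_0^1(\p_df)(xd)\,\ud x$ when $f|_{\p\Omega}=0$.

In (b) we have $f(d)=\int_0^1x^\alpha F(xd)\,\ud x$ with $F=(d\p_d+\alpha+1)f$. Dilation by $x$ commutes with $\p_t,d\p_d,Z_1,Z_2$, and its norm on $X^j$ is at most a constant times $\max(1,x^j)$. Statement (c) follows by integration in $d$ when $j<0$, and from the definition when $j\geq0$. Statement (d) is the Sobolev inequality on the half cylinder, applied to $|d|^{(b+1)/2}f$. For (e), differentiate the equation and use Gronwall's inequality at each $y$, followed by interpolation.
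\end{proof}

Near $\p\Omega$ we have $D_\kappa f=(D_\kappa d)\p_df+O_1(\p_tf,Z_1f,Z_2f)$. The covector $Dd$ is spacelike because it annihilates $v$. Consequently, for any covector $Y$,
\begin{equation}\label{eq:divcurl}
\p_dY=O\big(D_\kappa Y_\lambda-D_\lambda Y_\kappa,\ g^{\kappa\lambda}D_\kappa Y_\lambda,\ \p_tY,\ Z_1Y,\ Z_2Y\big),
\end{equation}
with coefficients that are smooth functions of $y$, $\p\eta$ and $g$.

\subsection{The linearized equations}
The basic identities are $(D_\mu f)\dot{}=D_\mu\dot f-D_\mu\xi^aD_af$ and $\dot J=JD_a\xi^a$. Define
\[
\tom=\omega-\cM^\sharp,\qquad A_{ab}=\frac{\sigma}{\fp N^2}(g_{ab}+u_au_b),\qquad Y_\lambda=(D_\lambda g)\dot{}\,.
\]
Then $\tom\in X^1$ and
\begin{equation}\label{eq:omega}
\tom_a-\tr D_ad\in dX^0.
\end{equation}
Differentiating \eqref{eq:C} and \eqref{eq:M} gives
\begin{align}
\dot\cC&=\Lambda\dot r+D_a\xi^a+N^{-1}u_a\p_t\xi^a+O_1(\dot g),\label{eq:Cdot}\\
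\dot\cM_a+\cM^\sharp_bD_a\xi^b&=A_{ab}\p_t^2\xi^b+N^{-1}u_a\p_t\dot r+D_a\dot r-\tom_bD_a\xi^b+O_1(\p_t\xi,\dot r,\dot g,\p_t\dot g,Y).\label{eq:Mdot}
\end{align}
The equation $\dot\cP=f$ is equivalent to
\begin{equation}\label{eq:Pdot}
(\dot\cM_a+\cM^\sharp_bD_a\xi^b)e^a_i=\tilde f_i,\qquad \tilde f_i:=f_i^\sharp+f_a^\flat e_i^a\in\cY.
\end{equation}
Indeed, either equation implies $\dot\cM=f$ on $\p\Omega$, and once $\dot\cM^\flat=f^\flat$ the two coincide.

For the energy estimates we use the unknowns $\zeta,q,h$ defined by
\begin{equation}\label{eq:good}
\xi^a=e_i^a\zeta^i,\qquad q=\dot r-\tom_a\xi^a,\qquad h=\dot g-\xi^aD_ag.
\end{equation}
Note that $Y=Dh+O(\xi)$. We also set
\[
A_{ij}=A_{ab}e_i^ae_j^b,\qquad B_i=N^{-1}u_ae^a_i+\tilde\p_it,\qquad \fg^{\kappa\lambda}=Jg^{-1}(\ud y^\kappa,\ud y^\lambda).
\]

\begin{lemma}\label{lem:lin}
In $\Omega$ we have
\begin{align}
\dot\cC&=\Lambda q+B_i\p_t\zeta^i+m^{-1}\p_i(m\zeta^i)+O(\zeta,h),\label{eq:L1}\\
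(\dot\cM_a+\cM^\sharp_bD_a\xi^b)e^a_i&=A_{ij}\p_t^2\zeta^j+B_i\p_tq+\p_iq+O(\zeta,\p_t\zeta,q,h,\p h).\label{eq:L2}
\end{align}
If $\cE=0$, then for variations with the regularity \eqref{eq:reg} we have, in distributions on $(0,T)\times\R^3$,
\begin{equation}\label{eq:L3}
J\dot\cE=\p_\kappa(\fg^{\kappa\lambda}\p_\lambda h)-\p_i(m\Theta\zeta^i)+O(h,\p h)+m\,O(\zeta,\p_t\zeta,q).
\end{equation}
Inside $\Omega$ these identities hold for any variation that is smooth in the open set $\Omega$. Finally, for some $c>0$ and all $(q,w)\in\R\times\R^3$,
\begin{equation}\label{eq:coercive}
\Lambda q^2+2qB_iw^i+A_{ij}w^iw^j\geq c\,(\Lambda q^2+|w|^2).
\end{equation}
\end{lemma}
\begin{proof}
Put $\zeta^0=\zeta^i\tilde\p_it$, so that $\xi^aD_a=\zeta^\kappa\p_\kappa$. Then
\[
D_a\xi^a=J^{-1}\p_\kappa(J\zeta^\kappa)=\p_i\zeta^i+(\tilde\p_it)\p_t\zeta^i+O(\zeta).
\]
By \eqref{eq:omega}, $\Lambda\tom_a\xi^a=\alpha\zeta^i\p_id/d+O(\zeta)$. Inserting both in \eqref{eq:Cdot} gives \eqref{eq:L1}. In \eqref{eq:Mdot} we have $D_a\dot r-\tom_bD_a\xi^b=D_aq+\xi^bD_a\tom_b$ with $D\tom\in X^0$. Since $e_i^aD_aq=\p_iq+(\tilde\p_it)\p_tq$, this gives \eqref{eq:L2}.

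For \eqref{eq:L3}, work in a small open set on which $\eta$ is injective. Let $\varphi=\hat\varphi\circ\eta$, where $\hat\varphi$ is a test function which is held fixed during the variation. Then
\[
\iint\cE\varphi J=-\iint\mathcal FJ+\iint m\Theta\varphi,\qquad \mathcal F=g^{\kappa\lambda}D_\lambda g\,D_\kappa\varphi+Q\varphi.
\]
Because $\cE=0$, the derivative of the left side is $\iint\dot\cE\varphi J$. Because $\mathcal F$ is Lipschitz, the derivative of $\iint\mathcal FJ$ is $\iint(\dot{\mathcal F}-\xi^aD_a\mathcal F)J$. The derivation $f\mapsto\dot f-\xi^aD_af$ annihilates $\varphi$ and $D\varphi$, and sends $g,Dg$ to $h,Dh$. The derivative of the last integral is $\iint m(\dot\Theta\varphi+\Theta\zeta^\kappa\p_\kappa\varphi)$. Therefore
\[
J\dot\cE=\p_\kappa(\fg^{\kappa\lambda}\p_\lambda h-m\Theta\zeta^\kappa)+m\dot\Theta+O(h,\p h).
\]
As $\dot\Theta=O(\p_t\xi,\dot r,\dot g)$, this is \eqref{eq:L3}. All of these computations are local.

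The covector $\mathsf b=N^{-1}u+\ud t$ annihilates $v$, and $g^{-1}(\mathsf b,\mathsf b)=N^{-2}+g^{-1}(\ud t,\ud t)$. The form $g+u\otimes u$ is nonnegative with kernel $\R v$, so $A$ is positive definite. Since $B_i=\mathsf b_ae^a_i$, the Cauchy--Schwarz inequality gives
\[
(B_iw^i)^2\leq\big(1+N^2g^{-1}(\ud t,\ud t)\big)\frac\fp\sigma A_{ij}w^iw^j.
\]
Now \eqref{eq:coercive} follows from \eqref{eq:pos} and $\fp\leq\sigma\Lambda$.
\end{proof}

\subsection{Energy estimates}
We write the equations $\dot\cC=f_0$, \eqref{eq:Pdot} and $\dot\cE=0$ as a first order system for
\[
U=(q,w,\zeta,\varpi,z,h),\qquad w=\p_t\zeta,\quad\varpi=\p_th,\quad z^i=m\Theta\zeta^i-\fg^{i\lambda}\p_\lambda h.
\]
The block $(\fg^{ij})$ is positive definite because the $\ud y^i$ annihilate $v$. Let $(\fg_{ij})$ be its inverse and let $\mathsf c_i=\fg_{ij}\fg^{j0}$. The definition of $z$ is equivalent to
\begin{equation}\label{eq:dh}
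\p_ih=\fg_{ij}(m\Theta\zeta^j-z^j)-\mathsf c_i\varpi .
\end{equation}
Let $\bar d=d$ if $\alpha>0$ and $\bar d=1$ if $\alpha=0$. In both cases $\bar d\Lambda\in X^0$, with a positive lower bound. We differentiate \eqref{eq:L1} and \eqref{eq:dh} in $t$, and use \eqref{eq:dh} to eliminate $\p_ih$. The result is
\begin{equation}\label{eq:system}
\begin{aligned}
\bar d\big(\Lambda\p_tq+B_i\p_tw^i+m^{-1}\p_i(mw^i)\big)&=\bar d\,\p_tf_0+O(q)+\bar d\,O(w,\zeta,\varpi,h)&&\text{in }\Omega,\\
B_i\p_tq+A_{ij}\p_tw^j+\p_iq&=\tilde f_i+O(U)&&\text{in }\Omega,\\
(\mathsf c_j\fg^{j0}-\fg^{00})\p_t\varpi+\mathsf c_j\p_tz^j+\p_iz^i&=O(\varpi,z,h)+m\,O(q,w,\zeta)&&\text{in }\R^3,\\
\mathsf c_i\p_t\varpi+\fg_{ij}\p_tz^j+\p_i\varpi&=O(\varpi,z)+m\,O(w,\zeta)&&\text{in }\R^3,
\end{aligned}
\end{equation}
together with $\p_t\zeta=w$ and $\p_th=\varpi$. For flat $U$, integration in $t$ returns \eqref{eq:dh} and the original equations. When $\alpha=0$ we add the time derivative of the boundary condition $\dot r/\tr=0$, which by \eqref{eq:omega} is
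\begin{equation}\label{eq:bc}
\p_t(q/\tr)+w^i\p_id=0\qquad\text{on }\p\Omega.
\end{equation}

Let $\cH$ be the Hilbert space with norm
\[
\|U\|^2=\int_\Omega m\Big(\frac{q^2}{\bar d}+|w|^2+|\zeta|^2\Big)\ud y+\mathbf 1_{\{\alpha=0\}}\int_{\p\Omega}q^2\,\ud S+\int_{\R^3}(|\varpi|^2+|z|^2+|h|^2)\,\ud y.
\]
When $\alpha=0$, the interior and boundary parts of $q$ are independent components of $\cH$. Let $\sD q=(\p_iq)$, viewed as an operator from the $q$ component of $\cH$ to the $w$ component. Its domain consists of all $q$ with $\int m|\p_yq|^2<\infty$; when $\alpha=0$ we also require the boundary part to be the trace of the interior part. Then $\sD$ is closed and densely defined, and its domain contains $C^\infty(\overline\Omega)$. Its adjoint is
\[
\sD^*w=-\bar d\,m^{-1}\p_i(mw^i)\quad\text{in }\Omega,\qquad\qquad \sD^*w=-w^i\p_id\quad\text{on }\p\Omega\text{ if }\alpha=0.
\]
Using the gradient on $H^1(\R^3)$ and its adjoint in the same way, we obtain a skew-adjoint operator
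\[
\bK U=(-\sD^*w,\ \sD q,\ 0,\ \p_iz^i,\ \p_y\varpi,\ 0).
\]
Equations \eqref{eq:system} and \eqref{eq:bc} now read
\begin{equation}\label{eq:abs}
\bM\p_tU+\bK U+\bB U=F.
\end{equation}
Here $\bM$ and $\bB$ are matrices of multiplication operators. The weights displayed in \eqref{eq:system} make them bounded on $\cH$. This remains true, with tame bounds, after fields of $\cZ$ are applied to their entries, since these fields reproduce the weights. The operator $\bM$ is symmetric. It is uniformly positive by \eqref{eq:coercive}, by the lower bound on $\tr$, and because the Schur complement in the $(\varpi,z)$ block is $-\fg^{00}>0$.

To allow sources that do not decay, let $\psi=\psi_{y_0}=\exp(-\sqrt{1+|y-y_0|^2})$ for $y_0\in\R^3$.

\begin{lemma}\label{lem:energy}
Let $F$ be flat with components in $X^0$. Then \eqref{eq:abs} has a unique solution such that $U(0)=0$, $\psi U\in C^1([0,T];\cH)$, and $\psi U(t)$ lies in the domain of $\bK$. It is flat and depends causally on $F$. The norms $\sup_{t,y_0}\sum_{|\beta|\leq k}\|\psi Z^\beta U(t)\|$ satisfy tame estimates. The same holds for a system of this form in $(\varpi,z,h)$ alone.
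\end{lemma}
\begin{proof}
Conjugating by $\psi$ adds to $\bB$ a multiplication operator of the same kind, uniformly in $y_0$. The ratio of two weights $\psi_{y_0}$ has bounded derivatives of all orders, so uniqueness will show that $U$ does not depend on $y_0$. We may thus drop $\psi$ and assume that $Z^\beta F\in\cH$ for all $\beta$. The identity
\begin{equation}\label{eq:energy}
\frac{\ud}{\ud t}\langle\bM U,U\rangle=\langle(\p_t\bM-2\bB)U,U\rangle+2\langle F,U\rangle
\end{equation}
gives $\|U(t)\|^2\lesssim\int_0^t\|F\|^2$, and hence uniqueness and causality.

For existence, we allow $\bM,\bB,F$ to depend smoothly on a parameter $\tau$. Replace $\bK$ by the bounded skew-adjoint operator $\bK_R=\bK\mathbf 1_{[0,R]}(|\bK|)$, and let $U_R$ solve the resulting ordinary differential equation with zero data. It is smooth and flat. Since $\bK_R$ is independent of $(t,\tau)$, a derivative of $U_R$ of order $k$ in $(t,\tau)$ solves the same equation, with a source that involves derivatives of $U_R$ of order at most $k$. By \eqref{eq:energy} and Gronwall's inequality, all these derivatives are bounded uniformly in $R$. A subsequence therefore converges weakly to a smooth flat function $U$ of $(t,\tau)$. For $V$ in the domain of $\bK$ we have $\bK_RV\to\bK V$, and so $\langle\bM\p_tU+\bB U-F,V\rangle=\langle U,\bK V\rangle$. As $\bK^*=-\bK$, the function $U$ lies in the domain of $\bK$ and solves \eqref{eq:abs}.

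Next let $\theta_\tau$ be a composition of flows of spatial fields of $\cZ$, for times $\tau=(\tau_1,\dots,\tau_k)$. Define $S_\tau$ on $\cH$ by pulling back $mw$ and $z$ under $\theta_\tau$ as vector densities, and the other components as scalars. The ratio $(d\circ\theta_\tau)/d$ is smooth and positive. Hence $S_\tau$ is composition with $\theta_\tau$ followed by a smooth invertible matrix, and $S_\tau^*$ has the same form with $\theta_\tau^{-1}$. The map $S_\tau$ preserves the domains of both gradients, and the pairings $\int mw^i\p_iq$ and $\int z^i\p_i\varpi$. Therefore $S_\tau^*\bK S_\tau=\bK$, and $U_\tau=S_\tau^{-1}U$ solves
\[
(S_\tau^*\bM S_\tau)\p_tU_\tau+\bK U_\tau+(S_\tau^*\bB S_\tau)U_\tau=S_\tau^*F.
\]
The coefficients are multiplication operators. They are smooth in $\tau$ in operator norm, because $\tau$ derivatives act on their entries as tangential fields. By the previous paragraph and uniqueness, $U_\tau$ is smooth in $(t,\tau)$. At $\tau=0$ each $\tau$ derivative acts on $U$ as $-Z$ plus a smooth matrix. By induction, $Z^\beta U\in\cH$ for all $\beta$.

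Finally let $\mathsf U_k(t)=\sum_{|\beta|\leq k}\|Z^\beta U(t)\|$. Applying \eqref{eq:energy} to the derivatives of $U_\tau$ at $\tau=0$ gives
\[
\mathsf U_k(t)^2\lesssim\int_0^t\Big(|F|_k+\sum_{l=1}^k(1+|\Phi|_{l+k_0})\,\mathsf U_{k+1-l}\Big)^2\ud t'.
\]
Gronwall's inequality absorbs the term $l=1$. Induction on $k$ and interpolation then yield $\mathsf U_k\lesssim|F|_k+|\Phi|_{k+k_0+1}|F|_0$.
\end{proof}

We say that $h$ has \emph{finite energy} if $\psi Z^\beta h$ and $\psi Z^\beta\p h$ are bounded in $L^2(\R^3)$, uniformly in $t$ and $y_0$, for each $\beta$. Functions in $X^1(\R^3)$ have finite energy.

\begin{lemma}\label{lem:wave}
Let $F\in X^0(\R^3)$, and consider on $[0,T]\times\R^3$ a system
\[
\p_\kappa(\fg^{\kappa\lambda}\p_\lambda h)=O(h,\p h)+F.
\]
Every finite energy solution lies in $X^2(\R^3)$. If $F$ is flat, there is a unique flat finite energy solution. It depends causally on $F$ and satisfies tame estimates in $X^2(\R^3)$.
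\end{lemma}
\begin{proof}
Existence, uniqueness and causality follow from Lemma~\ref{lem:energy}, by the reduction above with the fluid variables omitted. For a finite energy solution, Lemma~\ref{lem:calc}(d) gives $h,\p h\in X^{-1/2}$ on either side of $\p\Omega$. Since $\fg^{ij}\p_id\,\p_jd>0$, the equation gives $\p_d^2h=O(h,\p h,Z\p h,F)$ with $Z\in\cZ$. Thus $\p^2h\in X^{-1/2}$. Lemma~\ref{lem:calc}(c) gives $h,\p h\in X^0$, and the equation then gives $\p^2h\in X^0$ on either side.

Across $\p\Omega$ the function $h$ is continuous, because $\p h\in L^2_{\mathrm{loc}}$, and hence so are its tangential derivatives. The flux $\fg^{i\lambda}\p_id\,\p_\lambda h$ is continuous because the equation contains no surface measure. So $\p h$ is continuous and $h\in X^2(\R^3)$.
\end{proof}

\subsection{Normal derivatives}
\begin{lemma}\label{lem:normal}
Assume $\cE=0$, and let $(f_0,f)\in X^1_0\times\cY_0$. Let $(\xi,\varrho,\dot g)$ be a flat variation, smooth in the open set $\Omega$, which solves $\dot\cE=0$, $\dot\cC=f_0$ and \eqref{eq:Pdot} there. Suppose that $m\dot r\to0$ at $\p\Omega$, and that
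\begin{equation}\label{eq:boot}
\xi,\ \dot r,\ \dot g,\ Y\in X^j(\Omega)
\end{equation}
for some noninteger $j\in(-1-\alpha,0)$. Then $\xi\in X^2(\Omega)$ and $\varrho\in X^1(\Omega)$, with tame estimates.
\end{lemma}
\begin{proof}
We work near $\p\Omega$. Suppose \eqref{eq:boot} holds for some index $j$ with $-1-\alpha<j\leq1$. Write $\equiv$ for equality modulo $X^j$, and put $\xi'=\p_d\xi$. Equations \eqref{eq:Cdot} and \eqref{eq:Mdot} give
\begin{equation}\label{eq:normal1}
\alpha\varrho+\tr\,D_ad\,\xi'^a\equiv0,\qquad \p_d\dot r-\tom_a\xi'^a\equiv0.
\end{equation}
By \eqref{eq:omega}, $\tom_a\xi'^a\equiv\tr D_ad\,\xi'^a$. For $j\leq0$ this holds because $d\xi'\in X^j$, and for $j=1$ because $\xi'\in X^0$ and $dX^0\subset X^1$. Adding the two relations in \eqref{eq:normal1}, we find
\[
(d\p_d+\alpha+1)\varrho\equiv0.
\]
Since $d^{\alpha+1}\varrho=m\dot r\to0$, Lemma~\ref{lem:calc}(b) and \eqref{eq:normal1} show that
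\begin{equation}\label{eq:normal2}
\varrho,\quad D_ad\,\xi'^a,\quad\tom_a\xi'^a,\quad\p_d\dot r\quad\text{lie in }X^j.
\end{equation}

For the remaining components of $\xi'$, contract \eqref{eq:Pdot} with $Z\in\{Z_1,Z_2\}$. This gives $(\cM_a\tilde Z\eta^a)\dot{}-\cM_a^\flat\tilde Z\xi^a=Z^i\tilde f_i\in X^2$. By \eqref{eq:Mtan}, this means
\[
A_{ab}\tilde Z\eta^a\,\p_t^2\xi^b+(\cA_a-\cM^\flat_a)Z\xi^a+C_IZ\dot W^I+O_2(\p_t\xi,\dot W,\p_t\dot W)\in X^2 .
\]
All coefficients here are in $X^2$. When we apply $\p_d$, the terms in which it falls on a coefficient are therefore in $X^j$. Moreover $\dot s=0$, $\p_d\dot r\equiv0$, and
\begin{equation}\label{eq:normal3}
\p_d\dot g=Y_\lambda\p_d\eta^\lambda+\xi'^aD_ag\equiv\xi'^aD_ag.
\end{equation}
The total coefficient of $Z\xi'^a$ is thus $\cM_a-\omega_a-\cM_a^\flat=-\tom_a$. By \eqref{eq:normal2}, $\tom_aZ\xi'^a\equiv-(Z\tom_a)\xi'^a$. We arrive at
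\[
A_{ab}\tilde Z_l\eta^a\,\p_t^2\xi'^b\equiv O_1(\xi',\p_t\xi')\quad(l=1,2),\qquad\qquad D_bd\,\p_t^2\xi'^b\equiv O_1(\xi',\p_t\xi'),
\]
where the last relation comes from differentiating \eqref{eq:normal2} twice in $t$. The vectors $\tilde Z_1\eta,\tilde Z_2\eta$ span the kernel of $(D_bd)$, and $A$ is positive definite. Hence these three relations can be solved for $\p_t^2\xi'$, and Lemma~\ref{lem:calc}(e) gives $\xi'\in X^j$. If $j=1$, the proof is complete.

If $j\leq0$, then $\p_d\dot g\in X^j$ by \eqref{eq:normal3}. The definition of $Y$ and the equation $\dot\cE=0$ give
\[
D_\kappa Y_\lambda-D_\lambda Y_\kappa=O(\p\xi),\qquad g^{\kappa\lambda}D_\kappa Y_\lambda=O(\p\xi,\dot r,\dot g,Y).
\]
So $\p_dY\in X^j$ by \eqref{eq:divcurl}. By Lemma~\ref{lem:calc}(c), \eqref{eq:boot} holds with $j^+$ in place of $j$. After finitely many steps, each with tame estimates, we reach $j=1$.
\end{proof}

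\subsection{Proof of Proposition~\ref{prop:main}}\label{subsec:proofprop}
Part (a) is a case of Lemma~\ref{lem:wave}. We prove (b) in three steps.

\textbf{Step 1: Uniqueness.} A solution in the stated spaces has $q,\zeta,w,h\in X^1$. The corresponding $U$ solves \eqref{eq:system}, and also \eqref{eq:bc} if $\alpha=0$. We check that $\psi U$ is in the domain of $\bK$. The divergence of $z$ is bounded by \eqref{eq:system}. The only other point to verify is that a Lipschitz $w$ lies in the domain of $\sD^*$ when $\alpha>0$. If $\hat q$ is in the domain of $\sD$, integration by parts on $\{d>\delta\}$ leaves a boundary term of size at most $C\delta^\alpha\int_{\{d=\delta\}}|\hat q|$. This tends to zero along a sequence $\delta\to0$, because $\int d^{\alpha-1}\hat q^2<\infty$. Thus Lemma~\ref{lem:energy} determines $U$, and \eqref{eq:good} determines $(\xi,\varrho,\dot g)$. Causality follows in the same way.

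\textbf{Step 2: The boundary condition.} Conversely, let $U$ be given by Lemma~\ref{lem:energy}. Define $\xi$, $\dot r=d\varrho$ and $\dot g$ in $\Omega$ by \eqref{eq:good}. They are smooth in the open set $\Omega$, and by Lemma~\ref{lem:lin} they solve the equations of Lemma~\ref{lem:normal}. Lemma~\ref{lem:calc}(d) and \eqref{eq:dh} give
\[
\zeta\in X^{-(\alpha+1)/2},\qquad h,\p h\in X^{-1/2},\qquad q\in X^{-\alpha/2}\ \ (\alpha>0),\qquad q\in X^{-1/2}\ \ (\alpha=0).
\]
So \eqref{eq:boot} holds for any noninteger $j\in(-1-\alpha,-\frac{1+\alpha}2]$. It remains to see that $m\dot r\to0$. By \eqref{eq:omega},
\[
m\dot r=mq+\tr\,m\zeta^i\p_id+md\,O(\zeta),
\]
and the last term tends to zero. By \eqref{eq:L1}, $\p_d(m\zeta^i\p_id)$ is bounded by an integrable power of $d$. Hence $m\zeta^i\p_id$ has a uniform limit at $\p\Omega$.

If $\alpha>0$, then $mq\to0$. Also $\zeta=\int_0^tw$ lies in the domain of $\sD^*$, so $\int_\Omega\p_i(m\zeta^i\hat q)=0$ for all $\hat q\in C^\infty(\overline\Omega)$. The limit of $m\zeta^i\p_id$ is therefore zero. If $\alpha=0$, then $\p_yq\in X^{-1/2}$ by \eqref{eq:system}, so $q$ has a uniform limit as well. Integrating \eqref{eq:bc} in $t$ gives $q+\tr\zeta^i\p_id=0$ on $\p\Omega$. In both cases $m\dot r\to0$.

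\textbf{Step 3: Conclusion.} Lemma~\ref{lem:normal} gives $\xi\in X^2_0(\Omega)$ and $\varrho\in X^1_0(\Omega)$. By part (a) there is a unique $\dot g_1\in X_0^2(\R^3)$ such that $\dot\cE=0$ along $(E\xi,\varrho,\dot g_1)$. Both $h$ and $h_1=\dot g_1-(E\xi)^aD_ag$ are flat and have finite energy. Both make the right side of \eqref{eq:L3} vanish, with the same $\zeta$ and $q$. By Lemma~\ref{lem:wave}, $h_1=h$. Hence $\dot g_1=\dot g$ in $\Omega$, and $(\xi,\varrho,\dot g_1)$ is the required solution. Every step of its construction satisfies tame estimates.\qed

\section{The Iteration and the Proof of the Main Theorem}\label{sec:it}
We use the following form of the Nash--Moser theorem \cite[Part II, Theorem 3.1.1 and Part III, Theorem 1.1.1]{Ha}.

\begin{theorem}[Hamilton]\label{thm:NM}
Let $\Psi$ be a smooth tame map from an open subset of a tame Fr\'echet space to a tame Fr\'echet space. Suppose that $\Psi'(x)$ is bijective for every $x$, and that $(x,f)\mapsto\Psi'(x)^{-1}f$ is continuous and satisfies tame estimates. Then $\Psi$ is locally invertible, and its local inverses are smooth tame maps.
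\end{theorem}

Continuity of the inverses follows from the tame estimates and the resolvent identity, so we need not check it separately. Recall that a graded Fr\'echet space is tame if it is a tame direct summand of the space of exponentially decreasing sequences in a Banach space. Finite products and tame direct summands of tame spaces are tame.

\begin{lemma}\label{lem:tame}
The spaces $X_0^j(\Omega)$ and $X_0^j(\R^3)$, for $j=0,1,2$, and the space $\cY_0$ are tame.
\end{lemma}
\begin{proof}
The space $C_b^\infty(\R^k)$ of functions with bounded derivatives is tame by the Littlewood--Paley decomposition. By partitions of unity and Seeley extension, so is $C_b^\infty$ of $[0,T]\times\R^3$, of $[0,T]\times\p\Omega$, and of $[0,T]\times\p\Omega\times(-\infty,0]$. The last of these is $X^0$ of a one-sided collar, in the variable $\log|d|$.

On a collar, the map $f\mapsto(\p_d^jf,\ f|_{\p\Omega},\dots,\p_d^{j-1}f|_{\p\Omega})$ is a tame isomorphism of $X^j$ onto a product of such spaces. A partition of unity then shows that $X^j$ is tame. The map $f\mapsto(f\cdot\p d,\ f-\chi(d)(f\cdot\p d)\p d)$ sends $\cY$ to $X^1\times(X^2)^3$, and has the tame left inverse $(f_1,f_2)\mapsto\chi(d)f_1\p d+f_2$. So $\cY$ is tame.

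Finally, flat functions are the functions on $[-T,T]$ which vanish for $t\leq0$. Subtracting the Seeley extension in $t$ of $f|_{t\leq0}$ is a tame projection onto them.
\end{proof}

The next two lemmas allow us to change coordinates and labels.

\begin{lemma}\label{lem:coords}
Let $\Phi$ be a configuration.
\begin{enumerate}
\item[(a)] If $\tilde x\in\id+X^2(\R^3)$ and $\Box_g\tilde x$ is flat, then there is $x\in\tilde x+X^2_0(\R^3)$ with $\Box_gx=0$. Moreover $Dx\in X^2(\R^3)$.
\item[(b)] There is such an $\tilde x$ with $D\tilde x$ as close as we wish to the identity matrix at $t=0$.
\end{enumerate}
Consequently, for short time the metric can be written in wave coordinates, and the result is again a configuration. Smoothness up to $\p\Omega$ from both sides is preserved.
\end{lemma}
\begin{proof}
We have $J\Box_g=\p_\kappa(\fg^{\kappa\lambda}\p_\lambda\,\cdot)+O(\p\,\cdot)$, so $x$ exists by Lemma~\ref{lem:wave}. Applying $D_\nu$ to $g^{\kappa\lambda}D_\kappa D_\lambda x=H^\lambda D_\lambda x$ shows that $Dx\in X^1$ solves a system of the form in Lemma~\ref{lem:wave}. Hence $Dx\in X^2$.

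For (b), note that $\Box_g\eta=-H\in X^0$. Near $\p\Omega$, the operator $\Box_g$ is a positive multiple of $\p_d^2$ plus an operator which maps $d^{k+2}X^0$ to $d^{k+1}X^0$. By repeatedly integrating twice from $\p\Omega$, we find $x_k\in d^{k+2}X^0$ such that $\Box_g(\eta+\sum_{k<K}x_k)\in d^KX^0$ for all $K$. Put $x'=\sum_k\chi(d/\delta_k)x_k$. If the $\delta_k$ are small and decrease fast enough, then $x'$ is small in $C^1$, and $\Box_g(\eta+x')$ belongs to $\bigcap_Kd^KX^0$.

This class is preserved by differentiation and by multiplication by $X^0$. It therefore contains the Taylor coefficients in $t$ of the formal solution $x''$ of $\Box_gx''=-\Box_g(\eta+x')$ with zero Cauchy data. Sum them by Borel's lemma, and take $\tilde x=\eta+x'+x''$.

In the coordinates $x$ the inverse metric is $g^{\kappa\lambda}D_\kappa x^\mu D_\lambda x^\nu\in X^2$, and \eqref{eq:pos} persists for short time. If $\Phi$ is smooth on each side, then so is $x$, by solving $\Box_gx=0$ for $\p_d^2x$ and differentiating.
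\end{proof}

\begin{lemma}\label{lem:relabel}
Let $\mathcal O=\Omega$ or $\R^3$, and let $\eta,\tilde\eta\in\id+X^2(\mathcal O)$ have Jacobians bounded below. Let $\theta:[0,T']\times\overline{\mathcal O}\to[0,T]\times\overline{\mathcal O}$ be continuous, preserve the sign of $d$, and satisfy $\eta\circ\theta=\tilde\eta$. Then $f\circ\theta\in X^j(\mathcal O)$ whenever $f\in X^j(\mathcal O)$, for $j=0,1,2$.
\end{lemma}
\begin{proof}
The map $\theta$ is a local $C^{1,1}$ diffeomorphism, and $(d\circ\theta)/d$ is bounded above and below by positive constants. For $Z\in\cZ$ we have $Z(f\circ\theta)=\sum_{Z'\in\cZ}c_{Z'}(Z'f)\circ\theta$. The coefficients $c_{Z'}$ are smooth functions of $y$, $\theta$, $\p\theta$, $(d\circ\theta)/d$ and $Z(d\circ\theta)/d$. Near $\p\Omega$, the last two are averages along normal segments of derivatives of $d\circ\theta$ of order at most two.

It follows that if $\p\theta$ and $\p^2\theta$ have $k$ bounded $\cZ$ derivatives, then $f\circ\theta$ has $k+1$ for every $f\in X^0$. But $\p\theta$ and $\p^2\theta$ are smooth functions of $(\p\eta,\p^2\eta)\circ\theta$ and $(\p\tilde\eta,\p^2\tilde\eta)$, so they then have $k+1$ as well. Induction proves the case $j=0$, and the chain rule gives the others.
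\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textbf{Step 1: The reduced system.} Let $\Phi$ be a formal solution. By Lemma~\ref{lem:coords} we may assume that $H=0$. Then $\cC$ and $\cE$ are flat, and so is $\cM$ by the Bianchi identity. We seek a solution of the form
\begin{equation}\label{eq:ansatz}
(\eta^a+E\eta_*^a,\ \tr+\tr_*,\ g+g_*),\qquad(\eta_*,\tr_*,g_*)\in X^2_0(\Omega)\times X^1_0(\Omega)\times X_0^2(\R^3).
\end{equation}
The conditions \eqref{eq:pos} define an open set of such triples. On it, $\cE$, $\cC$ and $\cP$ are smooth tame maps into $X_0^0(\R^3)$, $X_0^1(\Omega)$ and $\cY_0$, by Lemma~\ref{lem:calc}(a) and \eqref{eq:Mtan}.

Consider first $\Psi_1(\eta_*,\tr_*,g_*)=(\eta_*,\tr_*,\cE)$. Its derivative is triangular, so Theorem~\ref{thm:NM} applies by Proposition~\ref{prop:main}(a) and Lemma~\ref{lem:tame}. Write $\Psi_1(0)=(0,0,F)$, and extend $F$ by zero to $t<0$. Since $F$ is flat, $F(\cdot-\delta)\to F$ in $X^0_0$ as $\delta\downarrow0$. Thus $(0,0,F(\cdot-\delta))$ is in the image of $\Psi_1$ for small $\delta$. This gives a flat correction of $g$ for which $\cE=0$ on $[0,\delta]$. We rename the corrected configuration $\Phi$, and replace $T$ by $\delta$.

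Now $\Psi_1(0)=0$. Inverting $\Psi_1$ again gives a smooth tame map $g_*=\cG(\eta_*,\tr_*)$, defined near $0$, for which $\cE=0$. Set
\[
\Psi_2(\eta_*,\tr_*)=(\cC,\cP)\big(\eta_*,\tr_*,\cG(\eta_*,\tr_*)\big).
\]
The derivative of $\cG$ is the unique solution of $\dot\cE=0$. So Proposition~\ref{prop:main}(b) says precisely that $\Psi_2'$ is everywhere invertible, with tame estimates. Theorem~\ref{thm:NM} and the same shift in time give a configuration \eqref{eq:ansatz} with $\cE=\cC=\cM=0$ on a shorter interval.

\textbf{Step 2: Einstein's equations.} In $\Omega$, the equations $\cC=\cM=0$, $\p_ts=0$ and $\p_r\rho=\sigma\p_rn$ imply $\nabla_\mu\mathsf T^{\mu\nu}=0$. The first derivatives of $\mathsf T$ are integrable in $\Omega$, and $\mathsf T^{\mu\nu}D_\mu d=p\,g^{\mu\nu}D_\mu d$ vanishes on $\p\Omega$. Hence $\mathsf T$ is divergence free in distributions on the whole spacetime.

The Bianchi identity holds in distributions for $C^{1,1}$ metrics, by mollification. Taking the divergence of the trace reversed form of $\cE=0$ therefore gives $\nabla^\mu\nabla_\mu H_\nu+\mathrm{Ric}_\nu{}^\mu H_\mu=0$. This is a homogeneous system of the form in Lemma~\ref{lem:wave}. The function $H\in X^1(\R^3)$ is flat, because all our corrections are. So $H=0$ and \eqref{eq:EE} holds. Flat corrections do not change the data, and (i) is proved.

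\textbf{Step 3: Dependence on parameters.} For (iii), use \eqref{eq:ansatz} with base point $\Phi_\varepsilon$. Add $\varepsilon$ to the arguments and to the values of $\Psi_1$ and $\Psi_2$. Their derivatives remain invertible, being triangular. Both maps send $0$ to $0$, so no shift in time is needed. Their inverses give a smooth curve of solutions of the reduced system on $[0,T]$, and Step 2 applies to each of them.

\textbf{Step 4: Uniqueness.} Let $\Phi_1,\Phi_2$ be solutions with the same data. We shrink $T$ whenever necessary. By Lemma~\ref{lem:coords} we may assume that $\Phi_1$ is in wave coordinates. We first bring $\Phi_2$ into the form \eqref{eq:ansatz} with base point $\Phi_1$.

Off $\p\Omega$ both solutions are smooth. The classical local uniqueness theorems for vacuum and for fluids of positive density \cite{CB} give an isometry $\theta$ from the second spacetime to the first, defined near $\{0\}\times(\R^3\setminus\p\Omega)$, which fixes the initial slice and preserves the fluid variables. Its spatial part equals $y$ in $\Omega$. Let $x=\eta_1\circ\theta$ and $P=\p x/\p\eta_2$. The chain rule and the transformation law for the Christoffel symbols give
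\begin{equation}\label{eq:iso}
\p\theta=(\p\eta_1\circ\theta)^{-1}P\,\p\eta_2,\qquad
\p_\kappa P^\mu_\nu=\big((\Gamma_2)^\lambda_{\nu\nu'}P^\mu_\lambda-(\Gamma_1\circ\theta)^\mu_{\lambda\lambda'}P^\lambda_\nu P^{\lambda'}_{\nu'}\big)\p_\kappa\eta_2^{\nu'}.
\end{equation}
We claim that all Taylor coefficients of $\theta-\id$ and $P$ at $t=0$ lie in $X^1(\R^3)$. This is true at order zero, since $P$ maps the frame formed by the $\p_i\eta_2$ and the unit normal to the corresponding frame of $\Phi_1$. Suppose it is true up to order $k$. The spatial coefficients of $\theta-\id$ vanish in $\Omega$, so they lie in $dX^0$. For $f\in X^1$ and $l\geq1$ we have $d^l\p_y^lf\in dX^0\subset X^1$. By the chain rule, the coefficients of $f\circ\theta$ up to order $k$ therefore lie in $X^1$. The time components of \eqref{eq:iso} now give the claim at order $k+1$.

Since $\p x=P\,\p\eta_2$, the Taylor coefficients of $x-\id$ lie in $X^2(\R^3)$. Let $\tilde x$ be their Borel sum. Then $\Box_{g_2}\tilde x$ is flat, and Lemma~\ref{lem:coords}(a) turns $\tilde x$ into wave coordinates for $\Phi_2$. After this change, both configurations solve the reduced system, and $\eta,g,Dg,u,r,s$ agree at $t=0$, the last three in $\Omega$.

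Next reparametrize $t$ along each fluid line of $\Phi_2$ so that $\eta_2^0=\eta_1^0$ in $\Omega$. This preserves \eqref{eq:reg} in $\Omega$, by Lemma~\ref{lem:relabel} applied to $(\eta_2^0,y)$ and $(\eta_1^0,y)$. The equations $\p_t\cC=\cM=0$ can be solved for $\p_tr$ and $\p_t^2\eta^a$, by \eqref{eq:coercive}, and $\cE=0$ can be solved for $\p_t^2g$. Hence $\Phi_2-\Phi_1$ is flat in $\Omega$. Let $\eta_*=\eta_2-\eta_1$ in $\Omega$. We relabel the exterior of the second spacetime so that its coordinate map becomes $\eta_1+E\eta_*$. For short time this is possible by the inverse function theorem, and Lemma~\ref{lem:relabel} shows that $g_2$ remains in $X^2(\R^3)$. By $\cE=0$, $g_2-g_1$ is flat in the exterior too. Thus $\Phi_2$ is given by a triple $\Xi=(\eta_*,\tr_*,g_*)$ as in \eqref{eq:ansatz}.

Form $\Psi_1$, $\cG$ and $\Psi_2$ with base point $\Phi_1$, and take the local inverses on convex neighborhoods of $0$. Their derivatives are causal. By integration along segments, they map functions which agree for $t\leq t_0$ to functions which agree for $t\leq t_0$. Since $\Xi$ is flat, $\Xi^\delta=\chi(t/\delta)\Xi$ tends to $0$ as $\delta\downarrow0$. Fix a small $\delta$, and choose $t_0>0$ such that $\Xi^\delta=\Xi$ for $t\leq t_0$. On this interval $\cE(\Xi^\delta)=0$, so $g_*^\delta=\cG(\eta_*^\delta,\tr_*^\delta)$ there. Consequently $\Psi_2(\eta_*^\delta,\tr_*^\delta)=0=\Psi_2(0)$ for $t\leq t_0$. It follows that $\eta_*$ and $\tr_*$ vanish for $t\leq t_0$, and then so does $g_*$. This proves (ii).

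\textbf{Step 5: Smoothness for integer $\alpha$.} Under the hypotheses of (iv), the functions $m,\eta^0,s,\fn_0$ and the initial values of $\eta,\p_t\eta$ are smooth on $\overline\Omega$. Suppose that $\eta,g\in X^j(\Omega)$ and $\tr\in X^{j-1}(\Omega)$ for some $j\geq2$. We improve $j$ by one.

By $\cE=0$ and \eqref{eq:divcurl} applied to $Dg$, we have $Dg\in X^j$. Then $\cM=0$ gives $\omega\in X^j$. Also $\omega_a-(\p_dr)D_ad\in dX^{j-1}\subset X^j$. The covector $(JD_ad)$ is a smooth nonzero multiple of $\tilde Z_1\eta\times\tilde Z_2\eta\in X^j$. Hence $J^{-1}\p_dr\in X^j$. By $\cC=0$, $\tr^\alpha J\in X^j$. Multiplying the two, we get
\[
(d\p_d+\alpha+1)\tr^{\alpha+1}=(\alpha+1)\tr^\alpha\p_dr\in X^j.
\]
Lemma~\ref{lem:calc}(b) gives $\tr\in X^j$. It follows that $J$, $\p_dr$ and $D_ad$ lie in $X^j$.

Put $\eta'^a=\p_d\eta^a$. From $e_i^aD_ad=\p_id$ we obtain $D_ad\,\eta'^a\in X^j$, and hence $\omega_a\eta'^a\in X^j$. Now apply $\p_d$ to the right side of \eqref{eq:Mtan}, which vanishes, and use $\p_dg=\p_d\eta^\lambda D_\lambda g$. As in the proof of Lemma~\ref{lem:normal}, the total coefficient of $Z\eta'^a$ is $-\omega_a$. We therefore find
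\[
A_{ab}\tilde Z\eta^a\,\p_t^2\eta'^b-O_j(\eta',\p_t\eta')\in X^j,\qquad Z=Z_1,Z_2.
\]
Together with $D_ad\,\eta'^a\in X^j$ and Lemma~\ref{lem:calc}(e), this gives $\eta'\in X^j$. So $\eta,g\in X^{j+1}(\Omega)$, which completes the induction.

In the exterior, $\eta$ is now smooth up to $\p\Omega$ by the definition of $E$. The same follows for $g$ by solving $\cE=0$ for $\p_d^2g$ and differentiating. This proves (iv).
\end{proof}

\end{document}
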